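# The non-archimedean Bass–Quillen problem and homotopy invariance of continuous K-theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth affinoid space over a complete non-archimedean field $k$. We prove that all vector bundles on the product of $X$ with the unit disc become extended from $X$ on one smaller disc. This answers a question of Kerz, Saito and Tamme in every rank; in characteristic $2$ we assume $[k:k^2]<\infty$. Over every $k$, we prove that vector bundles on smooth quasi-Stein spaces are invariant under the analytic affine line. We also prove that continuous K-theory is homotopy invariant, and agrees with analytic K-theory, for regular Tate rings with a quasi-excellent finite-dimensional ring of definition. No resolution of singularities is used.

## 1. Introduction

Let $k$ be a field complete for a nontrivial non-archimedean absolute value, and fix $\pi\in k$ with $0<|\pi|<1$. Write $\mathbb B_\rho$ for the closed disc of radius $\rho\in|k^\times|$, and $\mathbb B=\mathbb B_1$. A bundle on a product $X\times T$ is *extended* if it is isomorphic to a pullback from $X$.

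Algebraic K-theory is homotopy invariant on regular schemes. So are vector bundles on smooth affine varieties, by Lindel's solution of the geometric Bass–Quillen conjecture [Li]. This paper proves non-archimedean analogues of both facts.

### Previous results

Vector bundles on polydiscs are trivial (Lütkebohmert [Lü]). However, $\operatorname{Pic}(A)\to\operatorname{Pic}(A\langle t\rangle)$ need not be bijective for a smooth affinoid algebra $A$ (Gerritzen [Ge]). Kerz, Saito and Tamme therefore asked [KST0, Question 3] whether

$$\operatorname{Vec}_r(A)\longrightarrow \underset{t\mapsto\pi t}{\text{“lim”}}\ \operatorname{Vec}_r(A\langle t\rangle)\tag{1}$$

is a pro-isomorphism. They proved this for $r=1$. They also proved the version for $K_0$ when $k$ is discretely valued and $A$ has a regular model.

Sigloch [Si], following a suggestion of Wendt, conjectured a homotopy classification of vector bundles on smooth quasi-Stein spaces. She proved it in rank one, and reduced the general case to invariance under $\mathbb A^{1,\mathrm{an}}$.

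For continuous K-theory, Kerz [Ke] and Dahlhausen [Da] proved homotopy invariance in degrees $\le-\dim X$. In all degrees, pro-homotopy invariance and the comparison with analytic K-theory were proved in [KST1] assuming the existence of a regular model. Dahlhausen, Yaylali and Zhou [DYZ] recently treated local Tate pairs, and list the regular case as an open problem.

### New results

We use the condition

$$\operatorname{char}k\ne2\quad\text{or}\quad[k:k^2]<\infty.\tag{H}$$

It holds for all local fields and all perfect fields.

**Theorem A.** *Let $X=\operatorname{Sp}A$ be a smooth affinoid space over $k$.*

1. *Assume (H). There is $\rho\le1$, depending only on $X$, such that every vector bundle $E$ on $X\times\mathbb B$ is extended on $X\times\mathbb B_\rho$. Thus (1) is a pro-isomorphism for every $r$.*
2. *For arbitrary $k$, the same holds with $\rho$ depending only on $X$ and the line bundle $\det E|_{X\times0}$. The version of (1) for $K_0$ is a pro-isomorphism for every $k$.*

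**Corollary.** *Assume (H), and let $X\subset\mathbb B^n$ be smooth and closed. There is $\delta>0$ such that $f^*E\cong f'^*E$ for all vector bundles $E$ on $X$ and all maps $f,f':T\to X$ of affinoid spaces with $|f-f'|_{\sup}\le\delta$.*

For a single bundle these statements are elementary. Their content is that $\rho$ and $\delta$ do not depend on the bundle.

**Theorem B.** *Let $k$ be arbitrary and let $X$ be a smooth quasi-Stein space over $k$, for example a smooth affinoid space. Every vector bundle on $X\times\mathbb A^{1,\mathrm{an}}$ is extended.*

This is the statement to which [Si] reduces the conjectured bijection $[X,\mathrm{Gr}_r]_{\mathbb A^{1,\mathrm{an}}}\cong\operatorname{Vec}_r(X)$.

**Theorem C.** *Let $A$ be a regular complete Tate ring with a quasi-excellent ring of definition $A_0$ of finite Krull dimension, and let $\pi\in A_0$ be a pseudo-uniformizer. There are weak equivalences of pro-spectra*

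$$K^{\mathrm{cont}}(A)\xrightarrow{\ \sim\ }\underset{t\mapsto\pi t}{\text{“lim”}}\ K^{\mathrm{cont}}(A\langle t\rangle),\qquad K^{\mathrm{cont}}(A)\simeq K^{\mathrm{an}}(A).$$

Theorem C covers every regular affinoid algebra over a discretely valued field, in any characteristic. It follows from an algebraic theorem.

**Theorem D.** *Let $R$ be a quasi-excellent ring of finite Krull dimension, and let $\pi\in R$ be such that $R[1/\pi]$ is regular. For every $i\in\mathbb Z$ there is $N$ such that the substitutions $t\mapsto\pi^Nt$ and $t\mapsto0$ induce the same endomorphism of $K_i(R[t])$.*

Two cases are not settled here. One is independence of the determinant in Theorem A when (H) fails. The other is Theorem C without the hypothesis on $A_0$.

### Method

Motivic obstruction theory reduces Theorem A to a statement about cohomology classes of positive degree. Such a class is supported on a nowhere dense closed set $Z$. We construct flows along fibrations in curves for which $Z$ is finite over the base, with bounds independent of $Z$ (§3). A transfer argument shows that these flows preserve the class (§4). It is modelled on Suslin's rigidity theorem and Quillen's proof of Gersten's conjecture.

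Theorems A and B are proved in §§5–6. Theorems C and D are proved in §7, which is independent of §§2–6.

Throughout, $|\cdot|$ denotes the supremum norm, maximized over the entries of a vector or matrix. On a reduced affinoid algebra it is a complete norm defining the topology [BGR, 6.2.4]. All radii lie in $|k^\times|$.

## 2. Cohomological preliminaries

Let $k_0$ be the prime field of $k$. Our reference for this section is Morel [Mo].

Let $\mathbf{HI}$ be the abelian category of strictly $\mathbb A^1$-invariant Nisnevich sheaves on smooth $k_0$-schemes. The contraction $F_{-1}(U)=F(U\times\mathbb G_m)/F(U)$ is an exact endofunctor of $\mathbf{HI}$. A unit $v$ acts on $F_{-1}$ by translation on $\mathbb G_m$, and this action is written $\langle v\rangle$. The two resulting actions on $F_{-2}=\underline{\operatorname{Hom}}(\mathbf K_2^{MW},F)$ agree.

A *homotopy module* is a sequence $M=(M_j)$ in $\mathbf{HI}$ with identifications $(M_j)_{-1}=M_{j-1}$. It is a module over Milnor–Witt K-theory $\mathbf K^{MW}_*$, and $\langle v\rangle=1+\eta[v]$. Over a field,

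$$\langle v^2\rangle=1,\qquad [v^{-1}]=-\langle-1\rangle[v],\qquad K_{-1}^{MW}=\eta K_0^{MW}.$$

A *$\mathbb G_m$-sheaf* is an object $F\in\mathbf{HI}$ with an action of $\mathbb G_m$ by group automorphisms. For a line bundle $L$, let $F(L)$ be its twist by $L$. On $M_j$ we always use the action $\langle v\rangle$.

A *regular scheme* will mean a separated regular noetherian $k_0$-scheme of finite dimension. By Popescu's theorem, an affine regular scheme is a cofiltered limit of smooth affine $k_0$-schemes. The sheaves above, and their Nisnevich cohomology with supports, extend to regular schemes by passage to the limit. So do pullbacks, products and homotopy invariance.

Purity extends as well. Indeed, $k_0$ is perfect, so regular parameters have independent differentials and define smooth subschemes in the approximations. This gives the following standard facts.

**(P1)** Let $y$ be a point of codimension $c$ in a regular scheme $Y$. Then $H^i_y(Y,F(L))=0$ for $i\ne c$. Regular parameters and a generator of $L$ identify $H_y^c(Y,F(L))$ with $F_{-c}(\kappa(y))$. A change of parameters acts by $\langle\det\rangle$. The identification is compatible with products, and with pullbacks carrying regular parameters to regular parameters. For closed $W\subset Y$, the groups $H_W^*(Y,F(L))$ are computed by the Cousin complex, whose terms are $\bigoplus_{y\in W\cap Y^{(c)}}H^c_y(Y,F(L))$.

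**(P2)** Functions $a=(a_1,\dots,a_c)$ have a Thom class $\operatorname{th}(a)\in H^c_{V(a)}(Y,\mathbf K_c^{MW})$, the product of the boundaries of the symbols $[a_i]$. If $V(a)$ is regular of codimension $c$, then $\operatorname{th}(a)\cdot\theta$ depends only on $\theta|_{V(a)}$. For two regular systems of parameters $a$ and $Ua$ at a point, $\operatorname{th}(Ua)=\langle\det U\rangle\operatorname{th}(a)$ at that point.

We also need a theorem of Bachmann.

**(P3)** For every $F\in\mathbf{HI}$ there are a homotopy module $M$ and a map $\psi:M_0\to F$ such that $\psi_{-3}$ is an isomorphism, and $\operatorname{Hom}(M_0,F')=0$ whenever $F'\in\mathbf{HI}$ satisfies $F'_{-3}=0$.

Here $M_0=\underline\pi_0(f_3F)$, where $f_3F$ is the $3$-effective cover. This cover lies in the heart of $3$-effective $S^1$-spectra [BY, §6]. Over a perfect field, that heart is equivalent to the heart of $3$-effective $\mathbb P^1$-spectra [Ba, §4], so $M_0$ extends to a homotopy module. The other two properties follow from the universal property of $f_3F$.

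For a smooth affinoid space $X$, cohomology and generic points always refer to the scheme $\operatorname{Spec}\mathcal O(X)$.

## 3. Uniformly bounded flows

A *standard domain* is a Weierstrass domain $X$ in a polydisc in $\mathbb A^{n,\mathrm{an}}$, with $n\ge1$, such that $X+\mathbb B^n=X$. Polynomials are dense in $\mathcal O(X)$. Products of standard domains are standard, and so is $\mathbb B$. Expanding $a(x+v)$ in $v\in\mathbb B^n$ gives

$$|\partial_i a|\le|a|,\qquad |a(x)-a(x')|\le|a|\,|x-x'|\qquad(a\in\mathcal O(X)).\tag{2}$$

The following is a form of Kiehl's tubular neighbourhood theorem.

**Lemma 3.1.** *Every smooth affinoid space $X$ is a retract of a standard domain.*

*Proof.* Write $X=V(I)\subset\mathbb B^n$, where $I=(F_1,\dots,F_l)$ and $|F_j|\le1$. By smoothness, $d:I/I^2\to\mathcal O(X)^n$ has a left inverse. Lifting it gives $\nu_1,\dots,\nu_n\in I$ with $F_j-\sum_i\nu_i\partial_iF_j\in I^2$. Hence, for a suitable $C\ge1$, we have pointwise

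$$|\nu(y)|\le C|F(y)|,\qquad |F(y-\nu(y))|\le C^2|F(y)|^2$$

whenever $|F(y)|\le C^{-1}$.

For $\epsilon<C^{-2}$, the map $y\mapsto y-\nu(y)$ preserves $X'=\{|F|\le\epsilon\}$. Its iterates converge uniformly to a retraction $X'\to X$. Since $X'+\mathbb B_\epsilon^n=X'$, rescaling the coordinates makes $X'$ standard. ∎

Fix a standard domain $X$, with coordinates $(x,y)$ on $X\times X$. Fix also $u\in\mathcal O(X\times X)$ equal to $1$ on the diagonal. The entries of $y-x$ generate the ideal of the diagonal.

A *flow datum* consists of:

- a finite map $\phi:X\to\mathbb B^n$ whose Jacobian determinant is nonzero on each component;
- a matrix $b$ over $\mathcal O(X\times X)$ with $\phi(y)-\phi(x)=b\cdot(y-x)$;
- an index $j\in\{1,\dots,n\}$.

It is *adapted* to a Zariski closed set $Z\subset X$ if $(\phi_i)_{i\ne j}:Z\to\mathbb B^{n-1}$ is finite. Put

$$\xi=u\cdot\operatorname{adj}(b)e_j,\qquad\Delta=\det b.$$

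Then $b\xi=u\Delta e_j$ and $b(x,x)=D\phi(x)$.

Suppose $|u|,|\xi|\le\beta$ and $\epsilon\beta^2<1$. Put $S=X\times\mathbb B_\epsilon$, with coordinates $(x,s)$ and projection $p:S\to X$. By (2) and the contraction principle, the equation

$$y-x=s\,\xi(x,y)\tag{3}$$

has a unique solution $y=g(x,s)$. We call $g:S\to X$ the *flow*. It satisfies $|g-x|\le\epsilon\beta$ and $g=x+s\xi(x,x)+O(s^2)$. By (2), $u(x,g)$ is a unit.

Solving (3) for $x$ instead shows that $(g,s)$ is an automorphism of $S$. On $S\times X$ we can write

$$y-x-s\xi=U\cdot(y-g).\tag{4}$$

Along the graph of $g$, the matrix $U$ equals $1-s\,\partial_y\xi$ and is invertible. Thus (3) defines this graph as a closed subscheme.

**Proposition 3.2.** *There is $\beta\ge\max(1,|u|)$, depending only on $X$ and $u$, with the following property. For every nowhere dense Zariski closed $Z\subset X$ there are $m=n(n+1)$ flow data, adapted to $Z$ and with $|\xi|\le\beta$, whose flows $g_1,\dots,g_m$ connect nearby maps.*

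*Precisely, suppose $\epsilon\beta^2<1$. Let $T$ be a reduced affinoid space, and let $f,f':T\to X$ satisfy $|f-f'|<(\epsilon/\beta)^2$. Then there are $s_l:T\to\mathbb B_\epsilon$ such that the sequence $f_0=f$, $f_l=g_l(f_{l-1},s_l)$ ends with $f_m=f'$.*

*Proof.* **Choices independent of $Z$.** Take a Noether normalization $\phi:X\to\mathbb B^n$. For small $\lambda\in k$, the map $\phi+\lambda x$ has the same reduction, so it is finite [BGR, 6.3.5, Theorem 1]. Its Jacobian determinant $J_\lambda$ is a monic polynomial of degree $n$ in $\lambda$.

Choose distinct small $\lambda_0,\dots,\lambda_n$ such that each $J_{\lambda_\mu}$ is nonzero on every component. Interpolation gives $c_\mu\in k$ with $\sum_\mu c_\mu J_{\lambda_\mu}=1$. Fix matrices $b_\mu^0$ as above for the maps $\phi_\mu^0=\phi+\lambda_\mu x$.

**Adapting to $Z$.** The set $\phi^0_\mu(Z)$ lies in the zero set of some $w\in k\langle z_1,\dots,z_n\rangle$ of norm $1$. Let $\bar w$ be its reduction.

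For large $e$, the substitution $z_i\mapsto z_i+z_n^{e^i}$ for $i<n$ makes the top homogeneous part of $\bar w$ equal to $cz_n^N$, with $c\ne0$. After the further substitution $z_n\mapsto z_1+\dots+z_n$, the series $w$ is distinguished in every variable.

By Weierstrass preparation, we obtain a polynomial automorphism $\sigma_\mu$ over $\mathbb Z$, of Jacobian determinant $1$, such that $\phi_\mu=\sigma_\mu\circ\phi_\mu^0$ is adapted to $Z$ for every $j$.

The divided differences of $\sigma_\mu$ have integer coefficients. We can therefore choose a matrix $b_\mu$ for $\phi_\mu$ with $|b_\mu|\le|b_\mu^0|$. This is the source of uniformity in $Z$.

Use the data $(\phi_\mu,b_\mu,j)$ for all $\mu$ and $j$. Let $\Xi$ be the $n\times m$ matrix whose columns are their vectors $\xi(x,x)$. Let $\Lambda$ be the $m\times n$ matrix obtained by stacking the matrices $c_\mu b_\mu(x,x)$. Then

$$\Xi\Lambda=\sum_\mu c_\mu J_{\lambda_\mu}=1.$$

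Choose $\beta\ge1$ bounding $u$, $\Lambda$ and all the $\xi$, independently of $Z$.

**Connecting nearby maps.** The composite of the flows has an expansion

$$x+\Xi(x)s+\sum_{|I|\ge2}\Psi_I(x)s^I,\qquad|\Psi_I|\le\epsilon^{-|I|},$$

where $s=(s_1,\dots,s_m)$. Put $s=\Lambda(f)w$, with $w\in\mathcal O(T)^n$. We must solve

$$w+\sum_{|I|\ge2}\Psi_I(f)(\Lambda(f)w)^I=f'-f.$$

Let $\delta=|f'-f|$. On $|w|\le\delta$, the nonlinear term has Lipschitz constant at most $(\beta/\epsilon)^2\delta<1$. So a solution exists there, and it satisfies $|s|\le\beta\delta\le\epsilon$. ∎

## 4. Uniform rigidity of cohomology

Let $X$ be a smooth affinoid space, $L$ a line bundle on $X$, and $F$ a $\mathbb G_m$-sheaf. Put

$$N^i_\rho(X,F,L)=\ker\bigl(H^i(X\times\mathbb B_\rho,F(L))\to H^i(X\times0,F(L))\bigr).$$

Call $(F,i)$ *rigid* if for all $X$ and $L$ there is $\rho\le1$ such that $N_1^i\to N_\rho^i$ is zero, where $\rho$ must be independent of $L$ when (H) holds.

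**Theorem 4.1.** *The pair $(F,i)$ is rigid for every $\mathbb G_m$-sheaf $F$ and every $i\ge2$. The pair $(M_0,i)$ is rigid for every homotopy module $M$ and every $i\ge1$.*

The proof occupies this section.

### 4.1. A trace

**Lemma 4.2.** *Let $S$ be a smooth affinoid space, $X\subset\mathbb A^{n,\mathrm{an}}$ a standard domain, and $Y=S\times X$. Let $M$ be a homotopy module and $L'$ a line bundle on $S$. For Zariski closed $W\subset Y$ finite over $S$, there are homomorphisms*

$$\int:H_W^{n+i}(Y,M_n(L'))\to H^i(S,M_0(L')),$$

*compatible with enlarging $W$. They satisfy $\int\operatorname{th}(y-f)\cdot\theta=\theta$ for all $f:S\to X$ and $\theta\in H^i(S,M_0(L'))$.*

*Proof.* Put $R=\mathcal O(S)$. The map $e:\operatorname{Spec}\mathcal O(Y)\to\mathbb A^n_R$ comes from an open immersion into the relative analytification. It is flat, injective on closed points, and an isomorphism on their completed local rings.

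The map $R[y]\to\mathcal O(W)$ has dense image. It is surjective, because submodules of finite $R$-modules are closed. Thus $W$ maps isomorphically onto a closed subscheme $W_0\subset\mathbb A_R^n$. Checking at closed points gives $e^{-1}W_0=W$ as schemes. By flatness and (P1), $e$ identifies the Cousin complexes with supports in $W_0$ and $W$.

Since $W_0$ is finite over $R$, it is closed in $(\mathbb P_R^1)^n$ and disjoint from the divisors at infinity. Define $\int$ by the Pontryagin–Thom collapse from $(\mathbb P_R^1,\infty)^{\wedge n}$, followed by the suspension isomorphism. Normalize the latter so that $\operatorname{th}(y)\cdot\theta\mapsto\theta$. The formula for general $f$ follows from the homotopy $\operatorname{th}(y-\lambda f)$ on $\mathbb A^n_{R[\lambda]}$. ∎

### 4.2. Flows preserve classes

Let $X$ be standard and $L$ a line bundle on $X$. On $X\times X$ put $\mathcal L=\mathcal Hom(\mathrm{pr}_2^*L,\mathrm{pr}_1^*L)$. We choose a section $\ell$ of $\mathcal L$, the function $u$, and the radius $\epsilon$ in one of two ways. In both, $\beta$ is given by Proposition 3.2 and $\epsilon\beta^2<1$.

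**Choice I.** Take $\ell$ equal to the identity on the diagonal. Take $u$ equal to $1$ on the diagonal and to $0$ on the disjoint closed set $V(\ell)$. Here $\beta$ and $\epsilon$ may depend on $L$.

**Choice II.** Take $u=1$. Apply the rank one case of (1), namely [KST0, Theorem 4], to $X\times\mathbb B^n$ and the pullback of $\mathcal L$ along $(x,v,t)\mapsto(x,x+tv)$. This gives $r\le1$, independent of $L$, such that $\mathcal L$ is trivial on the Weierstrass domain $\{|y-x|\le r\}$.

Approximate a generator there by a global section $\ell$, so that $\ell$ has no zeros on this domain. Require $\epsilon\beta<r$, and require $\epsilon\beta<|4|r$ if $\operatorname{char}k\ne2$. Here $\beta$ and $\epsilon$ are independent of $L$.

With either choice, $\ell$ has no zeros on the graphs $\Gamma_p,\Gamma_g\subset S\times X$ of $p$ and of any of our flows $g$.

In the next two lemmas, $g$ is the flow of a datum adapted to $Z$, with $|\xi|\le\beta$. We say that $g$ *preserves* $\alpha\in H_Z^i(X,F(L))$ if some isomorphism $g^*L\cong p^*L$ carries $g^*\alpha$ to $p^*\alpha$ in $H^i(S,F(p^*L))$. After renumbering coordinates, we assume $j=n$.

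**Lemma 4.3.** *Use Choice I, or use Choice II with $\operatorname{char}k\ne2$. For every homotopy module $M$, the flow $g$ preserves every $\alpha\in H^i_Z(X,M_0(L))$.*

*Proof.* On $Y=S\times X$ put

$$v=y-x,\qquad v'=v-s\xi,\qquad\tau=bv,\qquad C=V(\tau_1,\dots,\tau_{n-1}).$$

The space $C=S\times_{\mathbb B^{n-1}}X$ is finite over $S\times\mathbb B$, so it has pure codimension $n-1$ in $Y$. We have

$$bv'=(\tau_1,\dots,\tau_{n-1},\tau_n-su\Delta).$$

Hence $C$ contains both $\Gamma_p=V(v)$ and $\Gamma_g=V(v')$.

At a point of $C$, both $v$ and $\xi$ lie in the kernel of the first $n-1$ rows of $b$. If $\xi\ne0$, this kernel is a line. So on $C_{\mathrm{red}}\setminus\Gamma_p$ there is a regular function $\chi$ with $\xi=\chi v$. Put

$$h=1-s\chi.$$

Then $v'=hv$, so $h$ is a unit on $C_{\mathrm{red}}\setminus(\Gamma_p\cup\Gamma_g)$.

Define a Cousin cochain $\omega$ of degree $n-1$, with coefficients in $\mathbf K_{n-1}^{MW}(\mathcal L)$, as follows. At the generic points of $C$ where $s\ell\ne0$, its component is

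$$\langle s\rangle\operatorname{th}(\tau_1,\dots,\tau_{n-1})\otimes\ell.$$

Its other components are zero. We compute the boundary of $\omega\cdot[h]$ at each point $z\in C$ of codimension $n$ in $Y$.

*Points outside the two graphs.* Here $h$ lifts to a unit of the local ring of $Y$. Hence

$$\partial_z(\omega[h])=\partial_z(\omega)\,[h(z)].$$

The first factor vanishes unless $s(z)=0$ or $\ell(z)=0$. It lies in a twist of $K_{-1}^{MW}(\kappa(z))$, so it is divisible by $\eta$. Since $\eta[a^2]=0$, it suffices to show that $h(z)$ is a square in these two cases.

If $s(z)=0$, then $h(z)=1$. If $\ell(z)=0$ in Choice I, then $\xi(z)=0$, and again $h(z)=1$. In Choice II we have $|v|>r$ on the affinoid space $(C\cap V(\ell))_{\mathrm{red}}$. There $|s\chi|\le\epsilon\beta/r<|4|$, so the binomial series gives a square root of $h$. Thus the boundary at $z$ is zero.

*Generic points of the graphs.* At these points $s$, $u$, $\ell$ and $\Delta$ are nonzero. For $\Delta$, this follows by specializing to $s=0$, where it is the Jacobian determinant of $\phi$. Thus $b$ is invertible there, and on $C$ we have

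$$h=(\tau_n-su\Delta)/\tau_n.$$

The next two formulas hold up to a common sign depending only on $n$.

At a generic point of $\Gamma_g$, the function $h$ is a uniformizer on $C$, and $\tau_n$ takes the value $su\Delta$. By (P2) and (4), the boundary is

$$\langle s\rangle\langle su\Delta\rangle\operatorname{th}(bv')\otimes\ell=\langle u\det U\rangle\operatorname{th}(y-g)\otimes\ell.$$

At a generic point of $\Gamma_p$, the function $h^{-1}$ is a uniformizer, and $u$ takes the value $1$. The boundary is

$$-\langle-1\rangle\langle s\rangle\langle-s\Delta\rangle\operatorname{th}(bv)\otimes\ell=-\operatorname{th}(y-x)\otimes\ell.$$

Let $w=(u\det U)|_{\Gamma_g}\in\mathcal O(S)^\times$. We have proved

$$\operatorname{th}(y-x)\otimes\ell=\langle w\rangle\operatorname{th}(y-g)\otimes\ell\quad\text{in }H_C^n(Y,\mathbf K_n^{MW}(\mathcal L)).\tag{5}$$

Multiply (5) by the pullback of $\alpha$ from the last factor of $Y$. The product has coefficients in $M_n(p^*L)$ and support in $S\times_{\mathbb B^{n-1}}Z$, which is finite over $S$. Enlarge this support by the two graphs and apply Lemma 4.2 and (P2). We obtain

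$$(\ell|_{\Gamma_p})_*\,p^*\alpha=\langle w\rangle(\ell|_{\Gamma_g})_*\,g^*\alpha.$$

Since $\langle w\rangle$ is induced by the automorphism $w$ of $p^*L$, the lemma follows. ∎

**Lemma 4.4.** *Use Choice II, in any characteristic. Let $i\ge1$, and let $Q$ be a $\mathbb G_m$-sheaf with $Q_{-i-1}=0$. The flow $g$ preserves every $\alpha\in H_Z^i(X,Q(L))$.*

*Proof.* We have $Q_{-i}(V\times\mathbb G_m)=Q_{-i}(V)$ for all $V$, so every action of $\mathbb G_m$ on $Q_{-i}$ is trivial. The identifications in (P1) in codimension $i$ are therefore independent of choices. Also, every Cousin cochain of degree $i$ is a cocycle.

Fix an isomorphism $g^*L\cong p^*L$ equal to the identity at $s=0$. Consider the flat map

$$e:\operatorname{Spec}\mathcal O(S)\to\operatorname{Spec}\mathcal O(X)[s].$$

It suffices to show that $g^*\alpha$ lies in the image of $e^*$. Homotopy invariance and restriction to $s=0$ then give $g^*\alpha=p^*\alpha$.

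By additivity, assume that $Z$ is integral of codimension $i$, with generic point $z$, and that $\alpha$ is given by $a\in Q_{-i}(\kappa(z))$. The scheme $g^{-1}Z\cong Z\times\mathbb B_\epsilon$ is integral. Let $w$ be its generic point, and put $w'=e(w)$.

The algebra

$$D=\mathcal O(X\times_{\mathbb B^{n-1}}Z)[s]/(y-x-s\xi)$$

is finite over $\mathcal O(X)[s]$. By (4), its pullback along $e$ is $\mathcal O(g^{-1}Z)$. Comparing lengths at $w$ shows that $D_{w'}=\kappa(w')$, and that the maximal ideal at $w'$ generates the maximal ideal at $w$.

Thus $w'$ has codimension $i$, and $g^*:\kappa(z)\to\kappa(w)$ factors through $\kappa(w')$. The image of $a$ in $Q_{-i}(\kappa(w'))$ defines a cocycle supported in the support of $D$. Its pullback is supported on $g^{-1}Z$ and has the same component at $w$ as $g^*\alpha$. The two classes are therefore equal. ∎

### 4.3. Proof of Theorem 4.1

By Lemma 3.1, we may assume that $X$ is standard. The groups $N_\rho^i$ are natural direct summands of cohomology, so they have long exact sequences. Shrinking twice shows that rigidity in a fixed degree is stable under extensions of $\mathbb G_m$-sheaves.

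**Step 1: the basic cases.** Let $i\ge1$ and $\alpha\in N_1^i(X,F,L)$. By (P1), $\alpha$ has a nowhere dense support $Z$ in the standard domain $X\times\mathbb B$. Apply Proposition 3.2 to this domain and to the maps

$$f,f':X\times\mathbb B_\rho\to X\times\mathbb B,\qquad f(x,t)=(x,0),\quad f'(x,t)=(x,t),$$

where $\rho<(\epsilon/\beta)^2$. If all the flows preserve $\alpha$, then $f^*\alpha=0$ implies $f'^*\alpha=0$. The radius $\rho$ does not depend on $\alpha$.

By Lemma 4.4, $(Q,i)$ is rigid whenever $Q_{-i-1}=0$. By Lemma 4.3, $(M_0,i)$ is rigid if $\operatorname{char}k\ne2$. In characteristic $2$, Lemma 4.3 gives a radius for each fixed $L$.

**Step 2: independence of $L$ in characteristic $2$.** Assume $[k:k^2]<\infty$. Let $M'\subset M$ be the sub-homotopy module generated by $M_0$. It is the sum of the images of all maps $\underline\pi_0(\Sigma^\infty V_+)\to M$, with $V$ smooth over $k_0$. Put $M^{(m)}=\eta^mM'$.

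On $M^{(m)}/M^{(m+1)}$ we have $\eta=0$, so twisting by $L$ has no effect. By Step 1 with $L=\mathcal O$, the degree zero parts of these quotients are rigid. It remains to show that $M_0^{(m)}$ vanishes on the Nisnevich site of $X\times\mathbb B$ for large $m$.

Let $K/k_0$ be a field with $[K:K^2]<2^m$. The zeroth stable homotopy sheaf of a smooth scheme is generated over $K$ by framed correspondences ([GP]; see [EHKSY] for arbitrary perfect base fields). Apply this to the schemes $V\times\mathbb G_m^m$. It shows that $M'_m(K)$ is generated by the Pontryagin–Thom traces of classes

$$\operatorname{th}(\varphi)[z_1]\cdots[z_m]a.$$

These classes live on étale neighbourhoods of finite subsets of affine spaces over $K$. The $z_l$ are units, and $a$ is a section of $M_0$.

Multiplication by $\eta^m$ replaces the symbols by $\prod_l(\langle z_l\rangle-1)$. This product vanishes in $GW(K')$ for every finite extension $K'/K$. Indeed, $[K':K'^2]<2^m$, so the corresponding bilinear Pfister form is isotropic and hence metabolic. By (P1), $M_0^{(m)}(K)=0$.

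The function fields of schemes étale over $\operatorname{Spec}\mathcal O(X\times\mathbb B)$ have bounded degree over their subfields of squares. Sections inject into generic stalks by (P1). This proves the required vanishing, so $(M_0,i)$ is rigid for all $i\ge1$.

**Step 3: general sheaves.** Let $F$ be a $\mathbb G_m$-sheaf and $i\ge2$. Let $t$ be the coordinate on $\mathbb G_m$, and define $\theta:F\to F_{-1}$ by sending $a$ to the class of $t\cdot a$. Its kernel has trivial action, and $\theta(v\cdot a)=\langle v\rangle\theta(a)$.

By stability under extensions, it suffices to treat two cases: $F$ has trivial action, or $F$ is a $\mathbb G_m$-subsheaf of a contraction. In the first case only $L=\mathcal O$ need be considered, so all actions can be ignored.

Take $\psi:M_0\to F$ from (P3). In the second case, $\psi$ is equivariant. To see this, view its failure of equivariance as a map $M_0\to\underline{\operatorname{Hom}}(\mathbb G_m,F)$. The contraction of this map is zero, because the two actions on a double contraction agree. Its image therefore has zero contraction, and so is zero by (P3).

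The kernel $F'$ and cokernel $Q$ of $\psi$ satisfy $F'_{-3}=Q_{-3}=0$. By (P1), $H^{i+1}(-,F'(L))=0$. Hence $N_1^i(X,M_0,L)$ surjects onto $N_1^i(X,\operatorname{im}\psi,L)$, and $(\operatorname{im}\psi,i)$ is rigid. The pair $(Q,i)$ is rigid by Step 1. Therefore $(F,i)$ is rigid. ∎

## 5. Proof of Theorem A

Fix a rank $r\ge1$. For an affine regular scheme $Y$, let $\mathcal B(Y)$ be the realization of the simplicial groupoid of rank $r$ bundles on $Y\times\Delta^\bullet$, where $\Delta^\bullet$ is the algebraic simplex. We use three known facts. They extend from smooth to regular schemes by Popescu's theorem.

- By [Li], $\pi_0\mathcal B(Y)=\operatorname{Vec}_r(Y)$, and the component of $P$ is the classifying space of the simplicial group $\operatorname{Aut}(P[\Delta^\bullet])$. So an automorphism $\gamma$ defines the trivial loop exactly when $\gamma=G(1)$ for some $G\in\operatorname{Aut}(P[s])$ with $G(0)=1$. We then call $\gamma$ *null-homotopic*.
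- The functor $\mathcal B$ satisfies Nisnevich descent and computes the motivic space $B\mathrm{GL}_r$ on affines [AHW, §5].
- Its homotopy sheaves are $\Pi_0=*$, $\Pi_1=\mathbb G_m$ via the determinant, and $\mathbb G_m$-sheaves $\Pi_i$ for $i\ge2$ [Mo].

Let $\mathcal B_m$ be the $m$-th Postnikov truncation of this sheaf. The Nisnevich homotopy dimension of $Y$ is at most $\dim Y$. Hence, for $m>\dim Y$, the map $\mathcal B(Y)\to\mathcal B_m(Y)$ is injective on $\pi_0$ and on $\pi_1$.

*Proof of Theorem A.* We may assume that $X$ is connected. By Serre's splitting theorem, only the finitely many ranks $r\le\dim X+1$ need be considered.

Let $E$ have rank $r$. Put $P=E|_{X\times0}$ and $L=\det P$, and write $P$ also for the extended bundle. Below, *shrinking* means restricting to a smaller disc and rescaling it to $\mathbb B$.

By [KST0, Theorem 4], after a shrinking that depends only on $X$, we have $\det E\cong L$. This gives a path from $P$ to $E$ in $\mathcal B_1(X\times\mathbb B)$.

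Suppose we have such a path in $\mathcal B_m(X\times\mathbb B)$. Its restriction to $X\times0$ is a loop. Composing with the pullback of the inverse loop, we may assume that this restriction is trivial.

The obstruction to lifting the path to $\mathcal B_{m+1}$ lies in $H^{m+1}(X\times\mathbb B,\Pi_{m+1}(L))$. It vanishes on $X\times0$, because the constant path lifts. By Theorem 4.1, it vanishes after a shrinking that depends only on $X$, $r$, $m$ and $L$. Under (H), the shrinking does not depend on $L$.

After $\dim X+1$ steps we have $m>\dim(X\times\mathbb B)$, and so $E\cong P$.

For the assertion about $K_0$, write $[E]=[E\oplus(\det E)^{-1}]-[(\det E)^{-1}]$. The first bundle has trivial determinant, and the second is covered by the rank one theorem. ∎

*Proof of the Corollary.* The proof of Lemma 3.1 gives a retraction $R:X'\to X$ with $X+\mathbb B_\epsilon^n\subset X'$. Apply Theorem A to $X\times\mathbb B_\epsilon^n$ and the pullback of $E$ along $(x,v,t)\mapsto R(x+tv)$. Let $\rho=|c|$ be the resulting radius. If $|f-f'|\le\epsilon\rho$, pulling back along $(f,(f'-f)/c,c)$ gives $f'^*E\cong f^*E$. ∎

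We also need the analogue of Theorem A for automorphisms. An isomorphism is *normalized* if it is the identity at $t=0$.

**Proposition 5.1.** *Let $P$ be a bundle of rank $r$ on a smooth affinoid space $X$, over any $k$. There is $c\le1$ such that, for every $\rho$, every normalized automorphism of $P$ over $X\times\mathbb B_\rho$ with determinant $1$ is null-homotopic over $X\times\mathbb B_{c\rho}$.*

*Proof.* We may assume $\rho=1$ and $r\ge2$. By [Mo, Chapter 7], $\Pi_2$ is $\mathbf K_2^{MW}$ for $r=2$, and is its quotient $\mathbf K_2^M$ for $r\ge3$.

The action of $\Pi_1$ on $\Pi_2$ is the standard one. Indeed, the first column map $\mathrm{SL}_2\to\mathbb A^2\setminus0$ is an $\mathbb A^1$-equivalence, and it turns conjugation by $\operatorname{diag}(1,v)$ into multiplication of one coordinate by $v$. Theorem 4.1 therefore shows that $(\Pi_{m+1},m)$ is rigid for every $m\ge1$.

The loop defined by the automorphism is trivial in $\mathcal B_1$. Suppose it is trivial in $\mathcal B_m$. Then its class in $\mathcal B_{m+1}$ comes from an element of $H^m(X\times\mathbb B,\Pi_{m+1}(\det P))$. Since the automorphism is normalized, we may subtract the restriction to $t=0$ and take this element in $N_1^m$. It dies after a shrinking independent of the automorphism. Repeat until $m>\dim X+1$. ∎

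## 6. Proof of Theorem B

We must make trivializations on larger and larger discs converge. For this we approximate null-homotopic automorphisms by polynomial ones. The following lemma adapts an argument of Vorst [Vo]. Unlike elementary generation, it also holds in rank two.

Let $R$ be a $k_0$-algebra. Call $G\in\mathrm{SL}_r(R[s])$ *rational* if it is pulled back from $\mathrm{SL}_r(\mathcal O(V)[s])$ along a map $\operatorname{Spec}R\to V$, where $V$ is a principal open subset of an affine space over $k_0$. Rational elements form a group.

**Lemma 6.1.** *If $R$ is a regular local $k_0$-algebra, every $G\in\mathrm{SL}_r(R[s])$ is rational.*

*Proof.* By Popescu's theorem, we may assume that $R$ is the local ring of a smooth $k_0$-variety at a closed point.

Over $\operatorname{Frac}(R)[s]$, the matrix $G$ is a product of elementary matrices. Thus $G=\Psi(c/h^e)$ for a morphism $\Psi:\mathbb A_{k_0}^N\to\mathrm{SL}_r$, a vector $c\in R[s]^N$, and a nonzero squarefree $h\in R$. If $h$ is a unit, we are done.

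Otherwise apply Gabber's presentation lemma ([CHK, Theorem 3.1.1], and [HK] over finite fields) to $V(h)$. After multiplying $h$ by a unit, we obtain a local ring $R_0$ of an affine space and a flat local map $R_0\to R$, with $h\in R_0$ and $R_0/h\cong R/h$.

For every $m$ we can write $c=c_0+h^{m+e}w$, with $c_0\in R_0[s]^N$ and $w\in R[s]^N$. For large $m$, depending only on $\Psi$ and $e$, the matrix

$$G_2=\Psi(c_0/h^e)^{-1}\Psi(c_0/h^e+h^mw)$$

is a universal polynomial in $c_0,h,w$. So it is a rational element of $\mathrm{SL}_r(R[s])$.

The matrix $GG_2^{-1}=\Psi(c_0/h^e)$ has coefficients in $R\cap R_0[1/h]=R_0$. It is therefore rational too. ∎

**Lemma 6.2.** *Let $A$ be a $k_0$-algebra, $P$ a finitely generated projective $A$-module, and $R$ an $A$-algebra that is a regular ring. Every null-homotopic automorphism of $P_R$ has the form $\Psi(z)$, where $\Psi\in\operatorname{Aut}(P\otimes_AA[Z_1,\dots,Z_N])$ and $z\in R^N$.*

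*Proof.* Automorphisms of the stated form make up a subgroup $\mathcal E(R)$, functorial in the $A$-algebra $R$. Let $G\in\operatorname{Aut}(P_{R[s]})$ with $G(0)=1$. As in Quillen's patching argument [Qu], the set

$$\mathfrak q=\{a\in R:\ G(s+aw)G(s)^{-1}\in\mathcal E(R[s,w])\}$$

is an ideal. It suffices to prove $\mathfrak q=R$, for then we can take $a=1$, $s=0$ and $w=1$.

Let $\mathfrak m\subset R$ be maximal. Trivialize $P$ on a principal open subset of $\operatorname{Spec}A$ containing the image of $\mathfrak m$. Since $R$ is reduced, $\det G=1$, and Lemma 6.1 applies over $R_{\mathfrak m}$.

Introduce variables for all the numerators and denominators involved. We obtain a polynomial $A$-algebra $B$, a map $B\to R$, and an element $\tilde a\in B$ with image $a\notin\mathfrak m$, such that over $R[1/a]$ the automorphism $G$ comes from some $\tilde G\in\operatorname{Aut}(P_{B[1/\tilde a][s]})$.

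The automorphism $\tilde G(s+w)\tilde G(s)^{-1}$ is the identity at $w=0$. By [Qu, Lemma 1], substituting $w\mapsto\tilde a^mw$ with $m$ large makes it descend to $B[s,w]$. After increasing $m$, its image over $R[s,w]$ is $G(s+a^mw)G(s)^{-1}$. Thus $a^m\in\mathfrak q\setminus\mathfrak m$. ∎

*Proof of Theorem B.* Write $X=\bigcup_jX_j$, an admissible increasing union of affinoids with $\mathcal O(X_{j+1})$ dense in $\mathcal O(X_j)$. Let $E$ be a bundle on $X\times\mathbb A^{1,\mathrm{an}}$, and put $P=E|_{X\times0}$. We may assume that the rank is constant and positive.

**Claim.** Given $j$, a radius $\rho$, and a neighbourhood $\mathcal U$ of $1$ in $\operatorname{Aut}(P|_{X_j\times\mathbb B_\rho})$, there is $\rho'\ge\rho$ with the following property. Every normalized automorphism $\gamma$ over $X_j\times\mathbb B_{\rho'}$ restricts on $X_j\times\mathbb B_\rho$ to a product $\gamma'\upsilon$, where $\gamma'$ is a normalized automorphism over $\mathcal O(X_{j+1})[t]$ and $\upsilon\in\mathcal U$.

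Take $c$ from Proposition 5.1 for $X_j$ and $P$. The unit $\det\gamma$ equals $1$ at $t=0$, so $|\det\gamma-1|\le1$, as one sees on each fibre. On the disc of radius $\rho/c$ it therefore satisfies $|\det\gamma-1|\le\rho/(c\rho')$.

Fix $e\in\operatorname{End}(P|_{X_j})$ of trace $1$. For large $\rho'$, the equation

$$\det(1+ze)=1+z+O(z^2)=\det\gamma$$

has a unique small solution $z$ on that disc. Thus $\gamma=\gamma_1(1+ze)$, where $\gamma_1$ is normalized and has determinant $1$. The factor $1+ze$ tends to $1$ as $\rho'\to\infty$, uniformly in $\gamma$.

On $X_j\times\mathbb B_\rho$, the automorphism $\gamma_1$ is null-homotopic. Lemma 6.2, with $A=\mathcal O(X_{j+1})$, writes it as $\Psi(w)$. Approximate $w$ by a vector $w'$ over the dense subring $\mathcal O(X_{j+1})[t]$. Then

$$\gamma'=\Psi(w'(t))\,\Psi(w'(0))^{-1}$$

approximates $\gamma_1$ as closely as we wish. This proves the claim.

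Choose increasing radii $\rho_j\to\infty$, and put $Y_j=X_j\times\mathbb B_{\rho_j}$. Fix ultrametric Banach algebra norms on the algebras $\operatorname{End}(P|_{Y_i})$. Let $\mathcal U_j$ consist of the automorphisms over $Y_j$ that lie within $2^{-j}$ of $1$ on every $Y_i$ with $i\le j$. Choose increasing radii $\rho'_j$ as in the claim.

By Theorem A(2), applied to a sufficiently large disc, there is a normalized isomorphism $P\to E$ over each $X_j\times\mathbb B_{\rho'_j}$. We choose such isomorphisms $\psi_j$ inductively.

Given $\psi_j$, take any $\psi$ at stage $j+1$. Write $\psi^{-1}\psi_j=\gamma'\upsilon_j$ on $Y_j$, as in the claim, and put $\psi_{j+1}=\psi\gamma'$. Then

$$\psi_{j+1}=\psi_j\upsilon_j^{-1}\quad\text{on }Y_j,\qquad\upsilon_j\in\mathcal U_j.$$

The maps $\psi_j$ and their inverses converge on every $Y_i$. The limits glue to an isomorphism $P\to E$. ∎

## 7. Continuous K-theory

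All K-theory in this section is nonconnective. For a small stable $R$-linear $\infty$-category $\mathcal C$, put

$$NK(\mathcal C)=\operatorname{cofib}\bigl(K(\mathcal C)\to K(\mathcal C\otimes_RR[t])\bigr).$$

This is a localizing invariant. For $a\in R$, the substitution $t\mapsto at$ induces a natural endomorphism $[a]$ of $NK$. Theorem D says that some $[\pi^N]$ kills $NK_i(R)$.

**Lemma 7.1.** *Let $E$ be a connective $\mathbb E_1$-algebra over $R$, and suppose $a\in R$ is zero in $\pi_0E$. For $j\ge1$, the operator $[a^j]$ kills $NK_j(E)$.*

*Proof.* The group $K_j$ of a connective ring spectrum depends only on its $(j-1)$-truncation [Wa, Proposition 1.1]. We may therefore replace $E$ by $\tau_{\le j-1}E$.

As a module over $E\otimes_RE^{\mathrm{op}}$, the algebra $E$ now has a Postnikov filtration with $j$ layers. Multiplication by $a$ is null on each layer, so $a^j$ is null as a bimodule endomorphism of $E$. Equivalently, $a^j$ is null as a natural endomorphism of the identity functor on $E$-modules.

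An $E[t]$-module is an $E$-module $M$ with an endomorphism $\theta$. The null-homotopy identifies the functors $(M,\theta)\mapsto(M,a^j\theta)$ and $(M,\theta)\mapsto(M,0)$. Their left adjoints are base change along $t\mapsto a^jt$ and along $t\mapsto0$. These are therefore equivalent and induce the same map on K-theory. ∎

The next lemma uses Auslander's category of coherent functors [Au].

**Lemma 7.2.** *Let $R$ be noetherian, $i\ge1$, and $x\in NK_i(R)$. There is a finitely generated module $G$, having $R$ as a summand, such that $x$ maps to zero in $NK_i(\operatorname{End}_R(G))$.*

Here we identify projective $\operatorname{End}_R(G)$-modules with the category $\operatorname{add}(G)$ of summands of finite sums of copies of $G$. The map is induced by $\operatorname{add}(R)\subset\operatorname{add}(G)$.

*Proof.* Let $\mathcal M$ be the category of finitely generated $R$-modules, with the **split** exact structure. It is the filtered union of the categories $\operatorname{add}(G)$. Let $\operatorname{Nil}$ denote the category of objects with a nilpotent endomorphism. By the description of $NK_i$ in terms of nilpotent endomorphisms [We, V.8.1], it suffices to show

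$$K_n(\operatorname{Nil}\mathcal M)=K_n(\mathcal M)\qquad(n\ge0).$$

Let $\mathcal F$ be the category of finitely presented contravariant additive functors on $\mathcal M$. Since $\mathcal M$ has kernels, $\mathcal F$ is abelian, its projective objects are the representable functors, and every object has projective dimension at most $2$.

An object $(F,\nu)$ of $\operatorname{Nil}\mathcal F$ with $\nu^l=0$ is a quotient of $(P[X]/X^l,X)$ for some projective $P$. After two such steps, the kernel has projective underlying object. Quillen's resolution and dévissage theorems give

$$K_n(\operatorname{Nil}\mathcal M)=K_n(\operatorname{Nil}\mathcal F)=K_n(\mathcal F)=K_n(\mathcal M).\qquad∎$$

*Proof of Theorem D.* By the Bass fundamental theorem, $NK_i(R)$ is a summand of $NK_{i+1}(R[z^{\pm1}])$, compatibly with $[\pi]$. The hypotheses pass to $R[z^{\pm1}]$. So we may assume $i\ge1$.

Let $\mathcal S=D^b_{\mathrm{coh}}(R)/\operatorname{Perf}(R)$. We first recall why one power of $\pi$ kills the identity of every object of $\mathcal S$; compare [IT].

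By Aoki's theorem [Ao], $D^b_{\mathrm{coh}}(R)$ has a strong generator. This means that every object is built from it by finite sums, shifts, retracts and a bounded number of extensions. In $\mathcal S$, the generator is a shift of a high syzygy module $\Omega$. Since $R[1/\pi]$ is regular of finite dimension, we may take $\Omega[1/\pi]$ projective.

Some power of $\pi$, acting on $\Omega$, then factors through a finite free module and is zero in $\mathcal S$. Exponents add in extensions. Hence there is $a=\pi^e$ with $a\cdot\mathrm{id}_M=0$ in the homotopy category of $\mathcal S$ for every $M$.

Let $x\in NK_i(R)$. Take $G$ from Lemma 7.2, and put $\Lambda=\operatorname{End}_R(G)$. Identify $\operatorname{Perf}(\Lambda)$ with bounded complexes over $\operatorname{add}(G)$. We obtain a map of localization sequences, up to idempotent completion:

$$\begin{array}{ccccc}
\operatorname{Perf}(R)&\to&\operatorname{Perf}(\Lambda)&\to&\operatorname{Perf}(E_0)\\
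\Vert&&\downarrow&&\downarrow\\
\operatorname{Perf}(R)&\to&D^b_{\mathrm{coh}}(R)&\to&\mathcal S.
\end{array}$$

Here $E_0$ is the endomorphism algebra of $G$ in the upper quotient. Its underlying module is

$$\operatorname{cofib}\bigl(G\otimes_R^{\mathbb L}\operatorname{Hom}_R(G,R)\to\Lambda\bigr),$$

so it is connective. The map $E_0\to\operatorname{End}_{\mathcal S}(G)$ therefore factors through the connective cover $E=\tau_{\ge0}\operatorname{End}_{\mathcal S}(G)$. We have $a=0$ in $\pi_0E$.

By the choice of $G$, the element $x$ is the boundary of an element of $NK_{i+1}(E_0)$. Thus $x$ lies in the image of

$$NK_{i+1}(E)\to NK_{i+1}(\mathcal S)\xrightarrow{\partial}NK_i(R).$$

Lemma 7.1 gives $[a^{i+1}]x=0$. The exponent $N=e(i+1)$ does not depend on $x$. ∎

*Proof of Theorem C.* By definition [KST1],

$$K^{\mathrm{cont}}(A)=\operatorname{cofib}\Bigl(K(A_0\text{ on }\pi)\to\underset n{\text{“lim”}}\ K(A_0/\pi^n)\Bigr).$$

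Thomason's excision theorem identifies $K(A_0\langle t\rangle\text{ on }\pi)$ with $K(A_0[t]\text{ on }\pi)$. Since $A$ is regular, $NK(A_0\text{ on }\pi)=NK(A_0)$. Hence the summand complementary to $K^{\mathrm{cont}}(A)$ in $K^{\mathrm{cont}}(A\langle t\rangle)$ is

$$\operatorname{cofib}\Bigl(NK(A_0)\to\underset n{\text{“lim”}}\ NK(A_0/\pi^n)\Bigr).$$

Pass to the pro-system along $[\pi]$. The homotopy pro-groups of the first term vanish by Theorem D. Those of the second vanish because $[\pi^n]$ is zero on $NK(A_0/\pi^n)$. All these spectra are uniformly bounded below by [KStT, Theorem B]. This proves the first weak equivalence.

For the second, put $A_0[\Delta^p_{\pi^j}]=A_0[t_0,\dots,t_p]/(\sum t_l-\pi^j)$. By [KST2, Theorem 2.4], there is a weak fibre sequence

$$\underset j{\text{“lim”}}\ \bigl|K(A_0[\Delta^\bullet_{\pi^j}]\text{ on }\pi)\bigr|\to\underset n{\text{“lim”}}\ K(A_0/\pi^n)\to K^{\mathrm{an}}(A).\tag{6}$$

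In simplicial degree $p$, the pro-system of rings is $A_0[t_1,\dots,t_p]$ with transition maps $t_l\mapsto\pi t_l$. Apply Theorem D to polynomial rings over $A_0$, one variable at a time. It shows that

$$K_i(A_0\text{ on }\pi)\to\underset j{\text{“lim”}}\ K_i(A_0[\Delta^p_{\pi^j}]\text{ on }\pi)$$

is a pro-isomorphism for all $i$ and $p$.

By [KStT, Theorem B], these spectra are bounded below uniformly in $p$ and $j$. So the spectral sequence of the realization has finitely many terms in each total degree. It identifies the first term of (6), up to weak equivalence, with $K(A_0\text{ on }\pi)$. Comparing with the definition of $K^{\mathrm{cont}}(A)$ gives $K^{\mathrm{cont}}(A)\simeq K^{\mathrm{an}}(A)$. ∎

## References

- [AHW] A. Asok, M. Hoyois, M. Wendt, *Affine representability results in $\mathbb A^1$-homotopy theory I: vector bundles*, Duke Math. J. 166 (2017).
- [Ao] K. Aoki, *Quasiexcellence implies strong generation*, J. reine angew. Math. 780 (2021).
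- [Au] M. Auslander, *Coherent functors*, Proc. Conf. Categorical Algebra (La Jolla, 1965), Springer, 1966.
- [Ba] T. Bachmann, *The zeroth $\mathbb P^1$-stable homotopy sheaf of a motivic space*, J. Inst. Math. Jussieu 22 (2023); arXiv:2003.12021.
- [BY] T. Bachmann, M. Yakerson, *Towards conservativity of $\mathbb G_m$-stabilization*, Geom. Topol. 24 (2020).
- [BGR] S. Bosch, U. Güntzer, R. Remmert, *Non-Archimedean Analysis*, Springer, 1984.
- [CHK] J.-L. Colliot-Thélène, R. Hoobler, B. Kahn, *The Bloch–Ogus–Gabber theorem*, Fields Inst. Commun. 16 (1997).
- [Da] C. Dahlhausen, *Continuous K-theory and cohomology of rigid spaces*, arXiv:1910.10437.
- [DYZ] C. Dahlhausen, C. Yaylali, Y. Zhou, *Representability of continuous K-theory in rigid analytic motivic $\mathbb A^1$-homotopy theory*, arXiv:2608.06209.
- [EHKSY] E. Elmanto, M. Hoyois, A. Khan, V. Sosnilo, M. Yakerson, *Motivic infinite loop spaces*, Camb. J. Math. 9 (2021); and *Framed transfers and motivic fundamental classes*, J. Topol. 13 (2020).
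- [GP] G. Garkusha, I. Panin, *Framed motives of algebraic varieties (after V. Voevodsky)*, J. Amer. Math. Soc. 34 (2021).
- [Ge] L. Gerritzen, *Zerlegungen der Picard-Gruppe nichtarchimedischer holomorpher Räume*, Compositio Math. 35 (1977).
- [HK] A. Hogadi, G. Kulkarni, *Gabber's presentation lemma for finite fields*, J. reine angew. Math. 759 (2020).
- [IT] S. Iyengar, R. Takahashi, *Annihilation of cohomology and strong generation of module categories*, arXiv:1404.1476.
- [Ke] M. Kerz, *On negative algebraic K-groups*, Proc. ICM 2018.
- [KST0] M. Kerz, S. Saito, G. Tamme, *Towards a non-archimedean analytic analog of the Bass–Quillen conjecture*, J. Inst. Math. Jussieu 19 (2020); arXiv:1608.00703.
- [KST1] M. Kerz, S. Saito, G. Tamme, *K-theory of non-archimedean rings I*, Doc. Math. 24 (2019).
- [KST2] M. Kerz, S. Saito, G. Tamme, *K-theory of non-archimedean rings II*, Nagoya Math. J. (2023); arXiv:2103.06711.
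- [KStT] M. Kerz, F. Strunk, G. Tamme, *Algebraic K-theory and descent for blow-ups*, Invent. Math. 211 (2018).
- [Li] H. Lindel, *On the Bass–Quillen conjecture concerning projective modules over polynomial rings*, Invent. Math. 65 (1981).
- [Lü] W. Lütkebohmert, *Vektorraumbündel über nichtarchimedischen holomorphen Räumen*, Math. Z. 152 (1977).
- [Mo] F. Morel, *$\mathbb A^1$-Algebraic Topology over a Field*, Lecture Notes in Math. 2052, Springer, 2012.
- [Qu] D. Quillen, *Projective modules over polynomial rings*, Invent. Math. 36 (1976).
- [Si] H. Sigloch, *Homotopy classification of line bundles over rigid analytic varieties*, arXiv:1708.01166.
- [Vo] T. Vorst, *The general linear group of polynomial rings over regular rings*, Comm. Algebra 9 (1981).
- [Wa] F. Waldhausen, *Algebraic K-theory of topological spaces I*, Proc. Sympos. Pure Math. 32 (1978).
- [We] C. Weibel, *The K-book*, Grad. Stud. Math. 145, Amer. Math. Soc., 2013.
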